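\documentclass[11pt,reqno]{amsart}
\usepackage[british]{babel}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[comma,sort&compress]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\makeatletter
\def\paragraph{\@startsection{paragraph}{4}%
  \z@\z@{-\fontdimen2\font}{\normalfont\itshape}}
\makeatother

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
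\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\Lda}{\Lambda}
\newcommand{\Ups}{\Upsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks[2]

\begin{document}
\title[Stiffness of the XY Model]{Stiffness and Long-Range Order of the XY Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the classical XY model on tori of side $L$ in dimension
$d\ge3$. We show that superfluid stiffness and long-range order set in
at the same inverse temperature $\beta_c$. More precisely, the free
energy cost of twisting the boundary condition is of order $L^{d-2}$
for every $\beta>\beta_c$, and it is $o(L^{d-2})$ for every
$\beta<\beta_c$. We also treat arbitrarily weakly coupled layers, for
which we rule out the decoupled phase proposed by Friedel. The proofs
use a comparison which removes the conservation law of the current,
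reflection inequalities and a Ward identity. In dimension three the
infrared bound is borderline for this argument. We improve it, by means
of a new differential inequality, to show that the two-point function
is $o(1/|x|)$ for every $\beta<\beta_c$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This article concerns the classical XY model, the basic lattice model of
a superfluid. A configuration assigns an angle $\theta(x)$ to each site
of the torus $\T_L=(\Z/L\Z)^d$. Its weight at inverse temperature
$\beta>0$ is $\exp[-\beta H(\theta)]$, with
\[
 H(\theta)=-\sum_{x\in\T_L}\sum_{j=1}^d\cos\bigl(\theta(x+e_j)-\theta(x)\bigr).
\]
There are two standard ways to detect the low-temperature phase. The
first is long-range order: the infinite-volume two-point function
$G_\beta(x)=\E_\beta[\cos(\theta(x)-\theta(0))]$ does not tend to zero.
This is the analogue of Bose--Einstein condensation. For $d\ge3$ it
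occurs above a finite threshold $\beta_c$, by the infrared bound of
\citet{FSS}. The second is stiffness. One twists the periodic boundary
condition by an angle $\alpha$ and records the increase
$F_L(\beta,\alpha)$ of the free energy. The helicity modulus
\[
 \Ups_L(\beta)=L^{2-d}\,\partial_\alpha^2F_L(\beta,\alpha)\big|_{\alpha=0}
\]
of \citet{FBJ} is, up to a constant, the superfluid density. We ask
whether the two notions define the same critical temperature.

In dimension two they describe different things. There is no long-range
order, but there is a Berezinskii--Kosterlitz--Thouless (BKT) phase
\citep{FS81}, at whose onset the stiffness is predicted to jump to a
positive value \citep{NK}. We refer to \citet{Chayes} and \citet{DL} for
related rigorous results. In dimension three, the equality of the two
temperatures is a basic assumption of the scaling theory of superfluids
\citep{Josephson,FBJ}, and the helicity modulus is routinely used to
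locate $\beta_c$ in simulations. For layered systems the assumption has
been disputed. \citet{Friedel} proposed an intermediate phase which is
stiff along the layers and has no coherence between them.
\citet{Korshunov} and \citet{DZBB} gave heuristic and numerical evidence
against it.

The corresponding question for the Ising model was settled long ago.
The surface tension vanishes when the magnetisation does \citep{BLP},
and it is positive throughout the ordered phase \citep{LP}. The first
statement holds in every dimension, so the planar XY model indicates
that its proof has no direct analogue for a continuous symmetry.
Nor can one appeal to exponential decay of correlations below $\beta_c$:
sharpness of the transition of the XY model is listed as open for all
$d\ge3$ by \citet[Section~1]{DAL}. To our knowledge, a stiff phase
without long-range order had not been excluded. We prove the following.
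\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item In every dimension $d\ge3$ the two critical temperatures agree.
As $L\to\infty$ along even integers,
\[
 \lim\Ups_L(\beta)=0\quad\text{for }\beta<\beta_c,\qquad
 \liminf\Ups_L(\beta)>0\quad\text{for }\beta>\beta_c
\]
(Theorems~\ref{thm:upper} and~\ref{thm:lower}). The same dichotomy holds
for $L^{2-d}F_L(\beta,\alpha)$ at every fixed $\alpha\in(0,\pi]$.
\item In dimension three, $G_\beta(x)=o(1/|x|)$ for every $\beta<\beta_c$
(Theorem~\ref{thm:decay}). The infrared bound gives only $O(1/|x|)$.
\item Friedel's phase does not exist, however weak the coupling between
the layers. Moreover, no slab is in a BKT phase when $\beta<\beta_c$
(Corollary~\ref{cor:layers}).
\end{enumerate}
We do not treat the single point $\beta=\beta_c$, and we do not prove
exponential decay below it.

Let us describe the proofs. Most of the work goes into the vanishing of
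the stiffness. In the Fourier expansion of the model, $L^{d-2}\Ups_L$ is
the variance of the winding number of an integer-valued, divergence-free
current. This is not a local quantity, and we first bound it by one. A
small magnetic field removes the divergence constraint. It can only
increase the variance, and it makes the covariances of the current
summable. The comparison rests on the inequalities of \citet{Ginibre} and
\citet{MMP}. Its counterpart for lattice Gaussians is due to \citet{RSD},
and \citet{CDH} use the latter in a similar way, dropping a constraint to
reach a field with summable covariances. Reflection positivity then moves
the variance from zero momentum to generic momenta, where the field can
be switched off. Here we adapt to currents the monotonicity along
diagonals which \citet{ADC} proved for spin two-point functions.

Next we fold the lattice along a hyperplane, as in \citet{MMS}, and apply
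a Ward identity of the kind used by \citet{AS}. This bounds the
correlations of a current with all parallel currents in a hyperplane at
distance $t$ by the single number $G_\beta(2te_1)$. (A different use of
folding to bound two-point functions from below appears in \citet{DCP}.)
It follows that the stiffness vanishes once $G_\beta(te_1)=o(1/t)$. For
$d\ge4$ the infrared bound is then enough. For $d=3$ we bound
$\partial_\beta G_\beta$ from below by a Dirichlet form built from
$G_\beta$ itself. If $tG_\beta(te_1)$ did not tend to zero, Hardy's
inequality would make this form so large that the infrared bound would
fail at a slightly larger $\beta$. Finally, positivity of the stiffness
above $\beta_c$ is the easier half. It follows the strategy of \citet{LP},
which is to differentiate the free energy difference in $\beta$.

\paragraph{Structure of the paper.}
The model and the results are stated in Section~\ref{sec:results}. We
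prove the decay of the two-point function in Section~\ref{sec:decay}, the
vanishing of the stiffness in Section~\ref{sec:upper} and its positivity
in Section~\ref{sec:lower}. Appendix~\ref{app:ineq} derives the
correlation inequalities in the form in which we need them.
Appendix~\ref{app:states} deals with infinite-volume limits and the
infrared bound.

\section{Main results}\label{sec:results}
Fix $d\ge3$ and $\kappa>0$. Put $\kappa_1=\kappa_2=1$ and
$\kappa_j=\kappa$ for $j\ge3$. The usual model has $\kappa=1$, while $d=3$
with small $\kappa$ describes weakly coupled layers. A \emph{bond} in
direction $j$ is a pair $b=(x,x+e_j)$. For such a bond we write
\[
 \kappa_b=\kappa_j,\qquad \nabla\theta(b)=\theta(x+e_j)-\theta(x),\qquad
 J(b)=J_j(x)=\sin\nabla\theta(b),
\]
and we call $J$ the \emph{current}. Let $\Lda_n=[-n,n]^d\cap\Z^d$. The
side $L\ge4$ of the torus is always even. We write $|x|$ for the
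$\ell^\infty$ norm of a lattice point and $|k|$ for the Euclidean norm of
a momentum. Constants $c,C>0$ may depend on $d$, $\kappa$ and the inverse
temperatures under consideration, but not on any length scale.

\begin{definition}[XY model]
Let $\Lda$ be a box or a torus, let $\beta>0$ and $h\ge0$, and let $A$ be
a real function on the bonds of $\Lda$. The \emph{XY model} with field $h$
and twist $A$ is the probability measure on $(\R/2\pi\Z)^\Lda$ with
partition function
\[
 Z_{\Lda,\beta,h}(A)=\int\exp\Bigl[\beta\sum_b\kappa_b
 \cos\bigl(\nabla\theta(b)+A(b)\bigr)+h\sum_x\cos\theta(x)\Bigr]\dd\theta,
\]
where $\dd\theta$ is the uniform probability measure. The expectation for
$A=0$ is $\E_{\Lda,\beta,h}$, and its limit along boxes increasing to
$\Z^d$ is $\E_{\beta,h}$. We omit $h$ when it is zero.
\end{definition}

\begin{definition}[Long-range order]
Set $G_\beta(x)=\E_\beta[\cos(\theta(x)-\theta(0))]$ and
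$g_\beta(t)=G_\beta(te_1)$. The \emph{order parameter} $M(\beta)\ge0$ and
the \emph{critical point} are given by
\[
 M(\beta)^2=\lim_{n\to\infty}\frac1{|\Lda_n|^2}\sum_{x,y\in\Lda_n}G_\beta(x-y),
 \qquad \beta_c=\inf\{\beta:M(\beta)>0\}.
\]
\end{definition}
These limits exist by Appendix~\ref{app:states}. It is classical that
$0<\beta_c<\infty$, and that $\beta_c$ is also the threshold for
spontaneous magnetisation \citep{FSS,BFL,MMP}.

\begin{definition}[Stiffness]
Let $\one_j$ be the indicator of the bonds in direction $j$. The
\emph{twist free energy} and the \emph{helicity modulus} in direction $j$
are
\[
 F_{L,j}(\beta,\alpha)=\log\frac{Z_{\T_L,\beta}(0)}{Z_{\T_L,\beta}(\alpha\one_j/L)},
 \qquad
 \Ups_{L,j}(\beta)=L^{2-d}\,\partial_\alpha^2F_{L,j}(\beta,\alpha)\big|_{\alpha=0}.
\]
\end{definition}

\paragraph{No stiffness without order.}
Our main theorem is the following.
\begin{theorem}\label{thm:upper}
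Let $d\ge3$, $\kappa>0$ and $\beta<\beta_c$. Then
\[
 \lim_{L\to\infty}\Ups_{L,1}(\beta)=0
 \qquad\text{and}\qquad
 \lim_{L\to\infty}\,\sup_{|\alpha|\le\pi}L^{2-d}F_{L,1}(\beta,\alpha)=0.
\]
\end{theorem}
By symmetry this covers all directions if $\kappa=1$, and the directions
along the layers otherwise.

\paragraph{Stiffness in the ordered phase.}
The converse holds in every direction.
\begin{theorem}\label{thm:lower}
Let $d\ge3$, $\kappa>0$ and $\beta>\beta_c$, and put
$I(\beta)=\int_{\beta_c}^\beta M(\gamma)^8\,\dd\gamma>0$. For every $j$
and $\alpha$,
\[
 \liminf_{L\to\infty}\Ups_{L,j}(\beta)\ge\kappa_jI(\beta),\qquad
 \liminf_{L\to\infty}L^{2-d}F_{L,j}(\beta,\alpha)\ge(1-\cos\alpha)\,\kappa_jI(\beta).
\]
\end{theorem}
The order $L^{d-2}$ is correct, since
$F_{L,j}(\beta,\alpha)\le\beta\kappa_j\alpha^2L^{d-2}/2$ by
Lemma~\ref{lem:twist}.

\paragraph{Beyond the infrared bound.}
Theorem~\ref{thm:upper} depends on the next result, whose essential case
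is $d=3$.
\begin{theorem}\label{thm:decay}
Let $d\ge3$, $\kappa>0$ and $\beta<\beta_c$. Then $tg_\beta(t)\to0$ as
$t\to\infty$.
\end{theorem}
For $\kappa=1$ this gives $G_\beta(x)=o(1/|x|)$, because
$G_\beta(x)\le g_\beta(|x|)$ by Lemma~\ref{lem:MMS}. The proof uses a
differential inequality which holds on any graph.

\begin{proposition}\label{prop:diff}
Consider finitely many angles with weight
$\exp[\sum_{\{u,v\}}K_{uv}\cos(\theta(u)-\theta(v))]$, where $K_{uv}\ge0$,
and let $G(x,y)=\E[\cos(\theta(x)-\theta(y))]$. For all sites $x,y$ and
$u\ne v$,
\begin{equation}\label{eq:diff}
 \frac{\partial G(x,y)}{\partial K_{uv}}\ge\frac12
 \Bigl(\sqrt{G(x,u)G(v,y)}-\sqrt{G(x,v)G(u,y)}\Bigr)^2.
\end{equation}
\end{proposition}

\paragraph{Layers and slabs.}
The three theorems have the following consequences.
\begin{corollary}\label{cor:layers}
Let $d=3$ and $\kappa>0$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
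\item If $\limsup_L\Ups_{L,1}(\beta)>0$, then $M(\beta')>0$ and
$\liminf_L\Ups_{L,3}(\beta')>0$ for every $\beta'>\beta$.
\item If $\beta<\beta_c$, the two-point function of the model with free
boundary conditions on any slab $\Z^2\times\{1,\dots,w\}$ decays
exponentially.
\end{enumerate}
\end{corollary}
\begin{proof}
In (i), Theorem~\ref{thm:upper} gives $\beta\ge\beta_c$, and
Theorem~\ref{thm:lower} applies to $\beta'$. For (ii), let $G$ be the
two-point function of the slab. If a finite set $B$ separates $x$ from
$y$, then $G(x,y)\le\sum_{u\in B}G(x,u)G(u,y)$ \citep{Lieb,Rivasseau}. Let
$B$ consist of the $8nw$ sites with $\max\{|u_1-x_1|,|u_2-x_2|\}=n$.
Lemmas~\ref{lem:ginibre}(i) and~\ref{lem:MMS} give
$\sum_{u\in B}G(x,u)\le8nw\,g_\beta(n)$. By Theorem~\ref{thm:decay} this
is less than one for large $n$, and we conclude by iteration.
\end{proof}
\begin{remark}
For $w=1$, part (ii) says that $\beta_c$ is at most the planar BKT point,
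for every $\kappa>0$. This special case also follows from
Lemma~\ref{lem:axis} and the planar critical exponent $1/4$ announced in
\citet{OpenAI}. We use no result on the planar model.
\end{remark}

\section{Proof of Theorem~\ref{thm:decay}}\label{sec:decay}
We need three classical facts, all proved or recalled in the appendices.
First, $G_\beta(x)$ is positive and non-decreasing in $\beta$. Second, by
Lemma~\ref{lem:MMS} it is non-increasing in each $|x_j|$, and for
$x=(x_1,x_2,x')$,
\begin{equation}\label{eq:MMS}
 G_\beta(|x_1|+|x_2|,0,x')\le G_\beta(x)\le
 G_\beta(\max\{|x_1|,|x_2|\},0,x').
\end{equation}
Third, all but countably many $\beta$ are \emph{regular} in the sense of
Definition~\ref{def:regular}. For regular $\beta<\beta_c$,
Lemma~\ref{lem:IR} gives
\begin{equation}\label{eq:IR}
 G_\beta(x)=\int_{[-\pi,\pi]^d}\e^{\ii k\cdot x}\,\nu_\beta(\dd k),\qquad
 0\le\nu_\beta(\dd k)\le\frac{C}{|k|^2}\,\dd k.
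\end{equation}
By monotonicity we may assume that $\beta$ is regular. We also fix a
regular $\beta'\in(\beta,\beta_c)$.

Let $Q_n=\{0,\dots,n-1\}^2\times\{0\}^{d-2}$, and for $|p|\le\pi$ let
\[
 D_n(p)=\Bigl|\frac1n\sum_{m=0}^{n-1}\e^{\ii mp}\Bigr|^2
 \le\min\Bigl\{1,\frac{\pi^2}{n^2p^2}\Bigr\}.
\]
For $0\le a\le1/2$ we then have
\begin{equation}\label{eq:D}
 \int_{-\pi}^\pi D_n(p)\,|p|^{-a}\,\dd p\le Cn^{a-1}.
\end{equation}

\subsection{The \texorpdfstring{$d\ge4$}{d>=4} case}
Here the theorem is contained in the next lemma.
\begin{lemma}\label{lem:axis}
For $t\ge1$, we have $g_{\beta'}(t)\le Ct^{-1}$ if $d=3$, and
$g_{\beta'}(t)\le Ct^{-3/2}$ if $d\ge4$.
\end{lemma}
\begin{proof}
By \eqref{eq:MMS} and \eqref{eq:IR},
\[
 g_{\beta'}(2n)\le\frac1{n^4}\sum_{x,y\in Q_n}G_{\beta'}(x-y)
 \le C\int_{[-\pi,\pi]^d}D_n(k_1)D_n(k_2)\frac{\dd k}{|k|^2}.
\]
If $d=3$, the integral of $|k|^{-2}$ over $k_3$ is at most
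$C|k_1k_2|^{-1/2}$. If $d\ge4$, put $k'=(k_3,\dots,k_d)$. Then
$|k|^{-2}\le|k_1k_2|^{-1/4}|k'|^{-3/2}$, and the last factor is
integrable in $k'$. Now use \eqref{eq:D} and the monotonicity of
$g_{\beta'}$.
\end{proof}

\subsection{The \texorpdfstring{$d=3$}{d=3} case}
Lemma~\ref{lem:axis} and \eqref{eq:MMS} show that
\begin{equation}\label{eq:pointwise}
 G_\gamma(x)\le\frac{C}{1+\max\{|x_1|,|x_2|\}},\qquad \gamma\le\beta'.
\end{equation}
We argue by contradiction. For the rest of the section we suppose that,
for some $\delta>0$,
\begin{equation}\label{eq:contra}
 g_\beta(t)\ge\delta/t\quad\text{for infinitely many }t.
\end{equation}
We first extend this lower bound from the axis to whole boxes.

\begin{lemma}\label{lem:spread}
There are $c_0>0$ and an infinite set $\cR$ of positive integers such that
$G_\beta(y)\ge c_0/r$ whenever $r\in\cR$ and $|y|\le3r$.
\end{lemma}
\begin{proof}
Let $t$ be large and satisfy \eqref{eq:contra}, and put
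$n=\lfloor t/2\rfloor$. For integers $s\ge0$, set
\[
 P(s)=\frac1{n^4}\sum_{x,y\in Q_n}G_\beta(x-y+se_3)
 =\int D_n(k_1)D_n(k_2)\cos(sk_3)\,\nu_\beta(\dd k).
\]
By \eqref{eq:MMS}, $P(0)\ge g_\beta(t)\ge\delta/(3n)$. By \eqref{eq:IR} and
\eqref{eq:D},
\[
 P(0)-P(s)\le\frac C{n^2}\int_\R\frac{1-\cos(sk_3)}{k_3^2}\,\dd k_3
 \le\frac{Cs}{n^2}.
\]
Take $s=\lfloor\varepsilon n\rfloor$. By \eqref{eq:pointwise}, the pairs
with $|x-y|\le\varepsilon n$ contribute at most $C(\varepsilon n+1)/n^2$
to $P(s)$. Fix $\varepsilon$ small in terms of $\delta$. For large $n$ the
other pairs then contribute at least $\delta/(8n)$. Hence some
$z=(z_1,z_2,0)$ with $|z|>\varepsilon n$ satisfies
$G_\beta(z+se_3)\ge\delta/(8n)$. If $|y|\le\varepsilon n/2$, then
\eqref{eq:MMS} and monotonicity give
\[
 G_\beta(y)\ge G_\beta(|y_1|+|y_2|,0,y_3)\ge G_\beta(|z|,0,s)
 \ge G_\beta(z+se_3)\ge\frac\delta{8n}.
\]
We take $\cR$ to be the set of the resulting integers
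$r=\lfloor\varepsilon n/6\rfloor$.
\end{proof}

\subsubsection{The differential inequality}
\begin{proof}[Proof of Proposition~\ref{prop:diff}]
For an integer-valued function $q$ on the sites, write
$\Gamma(q)=\E[\cos\ip q\theta]$. Lemma~\ref{lem:gram}, applied to two
copies of the model, provides vectors $V_q$ in a Hilbert space with
$(V_{s+t},V_{s-t})=\Gamma(s)\Gamma(t)$. Put
\[
 p=\delta_x-\delta_y,\qquad a=\delta_u-\delta_v,\qquad
 q=\delta_x+\delta_y-\delta_u-\delta_v,
\]
and let $X=G(x,u)G(v,y)$ and $Y=G(x,v)G(u,y)$. Then
\begin{align*}
 \|V_{p-a}-V_{p+a}\|^2&=\Gamma(p-a)+\Gamma(p+a)-2\Gamma(p)\Gamma(a)\\
 &=2\operatorname{Cov}\bigl(\cos\ip p\theta,\cos\ip a\theta\bigr)
 =2\,\frac{\partial G(x,y)}{\partial K_{uv}}.
\end{align*}
The choice $s=\delta_x-\delta_u$, $t=\delta_v-\delta_y$ gives
$(V_{p-a},V_q)=X$. Exchanging $u$ and $v$ gives $(V_{p+a},V_q)=Y$.
Moreover, $\|V_q\|^2=\Gamma(q)\le X+Y$ by Lemma~\ref{lem:gauss}. By the
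Cauchy--Schwarz inequality,
\[
 (X-Y)^2\le2(X+Y)\frac{\partial G(x,y)}{\partial K_{uv}}
 \le2\bigl(\sqrt X+\sqrt Y\bigr)^2\frac{\partial G(x,y)}{\partial K_{uv}}.
\]
This proves \eqref{eq:diff} if $X+Y>0$. If $X=Y=0$, it suffices that the
derivative is non-negative.
\end{proof}

\subsubsection{Conclusion of the proof}
Let $r\in\cR$ and $y=2re_1$. For $\gamma\in[\beta,\beta']$ and
$u\in\Lda_r$, Lemma~\ref{lem:spread} and \eqref{eq:pointwise} give
\begin{equation}\label{eq:two-sided}
 \frac{c_0}r\le G_\gamma(u-y)\le\frac Cr.
\end{equation}
From now on constants may depend on $c_0$, but not on $r$ or $\gamma$.
Define $f_\gamma(u)=\sqrt{G_\gamma(u)/G_\gamma(u-y)}$. We apply
\eqref{eq:diff} with $x=0$ in a large box, keep only the bonds inside
$\Lda_r$, and integrate over $\gamma$. Letting the box increase to $\Z^3$,
we obtain by bounded convergence
\begin{align*}
 G_{\beta'}(y)-G_\beta(y)
 &\ge\frac12\int_\beta^{\beta'}\sum_{b=(u,v)\subset\Lda_r}
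 \kappa_b\,G_\gamma(u-y)G_\gamma(v-y)\,\bigl(\nabla f_\gamma(b)\bigr)^2\,\dd\gamma\\
 &\ge\frac c{r^2}\int_\beta^{\beta'}\sum_{b\subset\Lda_r}
 \bigl(\nabla f_\gamma(b)\bigr)^2\,\dd\gamma.
\end{align*}
The left-hand side is at most $C/r$. Therefore
\begin{equation}\label{eq:energy}
 \int_\beta^{\beta'}\sum_{b\subset\Lda_r}\bigl(\nabla f_\gamma(b)\bigr)^2\,\dd\gamma\le Cr.
\end{equation}

Hardy's inequality on $\Z^3$ states that
$\sum_uf(u)^2/(1+|u|^2)\le C\sum_b(\nabla f(b))^2$ for finitely supported
$f$. (It follows from the inequality on $\R^3$ by multilinear
interpolation.) We apply it to $\chi f_\gamma$, where
$\chi(u)=\min\{1,(2-2|u|/r)_+\}$. This gives
\[
 \sum_{|u|\le r/2}\frac{f_\gamma(u)^2}{1+|u|^2}
 \le C\sum_{b\subset\Lda_r}\bigl(\nabla f_\gamma(b)\bigr)^2
 +\frac C{r^2}\sum_{u\in\Lda_r}f_\gamma(u)^2.
\]
By \eqref{eq:two-sided}, $crG_\beta(u)\le f_\gamma(u)^2\le CrG_{\beta'}(u)$
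on $\Lda_r$. By \eqref{eq:pointwise},
$\sum_{u\in\Lda_r}G_{\beta'}(u)\le Cr^2$, so the last term above is at
most $Cr$. We integrate over $\gamma$, use \eqref{eq:energy} and divide
by $r$ to find
\[
 (\beta'-\beta)\sum_{|u|\le r/2}\frac{G_\beta(u)}{1+|u|^2}\le C,\qquad r\in\cR.
\]
As $\cR$ is infinite, the series $\sum_uG_\beta(u)/(1+|u|^2)$ converges.
However, by Lemma~\ref{lem:spread} the sites with $r\le|u|\le2r$
contribute at least $c$ to it for every $r\in\cR$. This contradiction
shows that \eqref{eq:contra} is false, and Theorem~\ref{thm:decay}
follows.\qed

\section{Proof of the upper bound: Theorem~\ref{thm:upper}}\label{sec:upper}
The second-order cost of a twist $A$ is
\begin{equation}\label{eq:S}
\begin{split}
 \cS_{\Lda,\beta,h}(A)&=-\partial_s^2\log Z_{\Lda,\beta,h}(sA)\big|_{s=0}\\
 &=\E_{\Lda,\beta,h}\Bigl[\beta\sum_b\kappa_bA(b)^2\cos\nabla\theta(b)
 -\Bigl(\beta\sum_b\kappa_bA(b)J(b)\Bigr)^2\Bigr].
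\end{split}
\end{equation}
By Lemma~\ref{lem:twist}, it is non-negative and non-decreasing in $\beta$
and $h$. Note that $\Ups_{L,1}(\beta)=L^{-d}\cS_{\T_L,\beta}(\one_1)$. For
finitely supported $A$, let $\cS_{\beta,h}(A)$ be the infinite-volume
limit of \eqref{eq:S}.

Let $A_{s,r}$ be the indicator of the bonds $(x,x+e_1)$ with
$x\in[0,s-1]\times[0,r-1]^{d-1}$. We define the \emph{local stiffness}
\begin{equation}\label{eq:T}
 T_h(s,r)=\frac{\cS_{\beta,h}(A_{s,r})}{sr^{d-1}}
 =\sum_{x\in\Z^d}U_h(x)\Bigl(1-\frac{|x_1|}s\Bigr)_+
 \prod_{j=2}^d\Bigl(1-\frac{|x_j|}r\Bigr)_+,
\end{equation}
where
\[
 U_h(x)=\beta\,\E_{\beta,h}[\cos(\theta(e_1)-\theta(0))]\,\delta_0(x)
 -\beta^2\,\E_{\beta,h}[J_1(0)J_1(x)].
\]

\subsection{Proof of Theorem~\ref{thm:upper} using
Propositions~\ref{prop:local} and~\ref{prop:small}}
The first proposition bounds the helicity modulus by the local stiffness
of a cube. The second bounds the latter by the two-point function.

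\begin{proposition}\label{prop:local}
There is $r_0$ such that, for every regular $\beta$ and $r\ge r_0$,
\[
 \limsup_{L\to\infty}\Ups_{L,1}(\beta)\le5\,T_0(r,r).
\]
\end{proposition}

\begin{proposition}\label{prop:small}
Let $\beta>0$, let $N,s\ge1$ be integers and put $r=N^2s$. Then
\[
 T_0(r,r)\le\frac CN+\frac{2\beta N^2}{r}\sum_{t=1}^rt\,g_\beta(2t),
\]
where $C$ does not depend on $N$ or $s$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Since $\Ups_{L,1}$ is non-negative and non-decreasing in $\beta$, we may
assume that $\beta$ is regular. Combine the two propositions and let
$s\to\infty$ with $N$ fixed. By Theorem~\ref{thm:decay} the Ces\`aro mean
of $tg_\beta(2t)$ tends to zero, so $\limsup_L\Ups_{L,1}(\beta)\le C/N$.
As $N$ is arbitrary, $\Ups_{L,1}(\beta)\to0$. The second assertion follows,
because Lemma~\ref{lem:twist} gives
$0\le F_{L,1}(\beta,\alpha)\le\frac12\alpha^2L^{d-2}\Ups_{L,1}(\beta)$.
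\end{proof}

Both propositions use the following Ward identity, which is an
integration by parts. For a finitely supported real function $f$ and a
smooth local observable $X$,
\begin{equation}\label{eq:ward}
 \sum_xf(x)\,\E\Bigl[\frac{\partial X}{\partial\theta(x)}\Bigr]
 =\E\Bigl[X\Bigl(\beta\sum_b\kappa_b\nabla f(b)J(b)
 +h\sum_xf(x)\sin\theta(x)\Bigr)\Bigr].
\end{equation}
It holds on boxes and tori, and hence also for $\E_{\beta,h}$.

\subsection{Proof of Proposition~\ref{prop:local}}
Throughout this subsection $h>0$ and the pair $(\beta,h)$ is regular, so
that $\E_{\T_L,\beta,h}$ converges to $\E_{\beta,h}$. By
Lemma~\ref{lem:regular}, such $h$ can be taken arbitrarily small.

\subsubsection{Removing the conservation law}
\begin{lemma}\label{lem:field}
For every bond $b$ we have $\sum_{b'}|\E_{\beta,h}[J(b)J(b')]|<\infty$.
Moreover,
\[
 \limsup_{L\to\infty}\Ups_{L,1}(\beta)\le\sum_{x\in\Z^d}U_h(x).
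\]
\end{lemma}
\begin{proof}
Let $u_L(x)=\E_{\T_L,\beta,h}[\sin\theta(0)\sin\theta(x)]$, viewed as a
function on $\Z^d$ supported in $(-L/2,L/2]^d$, and let $u$ be its
pointwise limit. Given all the cosines $\cos\theta(x)$, the signs of the
sines form a ferromagnetic Ising model without field. Hence the
conditional expectation of $\sin\theta(x)\sin\theta(y)$ is non-negative.
Expanding each current as $\sin\theta(y)\cos\theta(x)-\cos\theta(y)\sin\theta(x)$,
we deduce that $u_L\ge0$ and
\begin{equation}\label{eq:dominate}
 \bigl|\E_{\T_L,\beta,h}[J(b)J(b')]\bigr|\le\sum_{x\in b}\sum_{y\in b'}u_L(y-x),
\end{equation}
with differences taken modulo $L$. The same bound holds in the limit,
with $u$ in place of $u_L$.

Take $X=\sin\theta(0)$ in \eqref{eq:ward}. On the torus, the choice
$f\equiv1$ gives
\[
 h\sum_xu_L(x)=\E_{\T_L,\beta,h}[\cos\theta(0)].
\]
By Fatou's lemma $u$ is summable, which proves the first assertion. In
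infinite volume, take $f$ to be the indicator of $\Lda_n$. By the same
conditioning, the sum over bonds in \eqref{eq:ward} contributes at most
$C\sum_{|x|\ge n}u(x)$ in absolute value. Letting $n\to\infty$, we get
$h\sum_xu(x)=\E_{\beta,h}[\cos\theta(0)]$. Thus
$\sum_xu_L(x)\to\sum_xu(x)$, and $u_L\to u$ in $\ell^1$ by Scheff\'e's
lemma. By \eqref{eq:dominate}, the current correlations have uniformly
small tails, so they converge in $\ell^1$ too. Monotonicity in $h$ now
yields
\[
 \Ups_{L,1}(\beta)\le L^{-d}\cS_{\T_L,\beta,h}(\one_1)
 \longrightarrow\sum_xU_h(x).\qedhere
\]
\end{proof}

\subsubsection{From zero momentum to generic momenta}
Let $m(b)$ be the midpoint of the bond $b$, and let $b_j=(0,e_j)$. For
$k\in\R^d$ and $j,l\in\{1,2\}$, define
\[
 S_{jl}(k)=\beta\,\E_{\beta,h}[\cos\nabla\theta(b_j)]\,\delta_{jl}
 -\beta^2\sum_{b'\parallel e_l}\E_{\beta,h}[J(b_j)J(b')]\,
 \e^{\ii k\cdot(m(b')-m(b_j))}.
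\]
By Lemma~\ref{lem:field}, this Hermitian $2\times2$ matrix is continuous
in $k$. It is positive semidefinite. To see this, take $\eta\in\mathbb C^2$
and let $A(b)=\eta_j\e^{\ii k\cdot m(b)}$ on the bonds of $\Lda_n$ in
direction $j\in\{1,2\}$. Apply $\cS_{\beta,h}\ge0$ to the real and imaginary
parts of $A$, add, divide by $|\Lda_n|$ and let $n\to\infty$. Note also
that $S_{11}$ is the Fourier transform of $U_h$.

\begin{lemma}\label{lem:momentum}
If $k\in[-\pi,\pi]^d$ and $|k_1|,|k_2|\le\pi/2$, then
$S_{11}(k)+S_{22}(k)\ge\frac12S_{11}(0)$.
\end{lemma}
\begin{proof}
We consider two choices of a normal vector $\nu$, an offset $o$, a
polarisation $\eta$ and a sign $\sigma$:
\begin{enumerate}[label=(\alph*)]
\item $\nu=e_j$ with $j\ge2$, \ $o=1/2$, \ $\eta=(1,0)$, \ $\sigma=1$;
\item $\nu=e_1-e_2$, \ $o=0$, \ $\eta=(1,-1)$, \ $\sigma=-1$.
\end{enumerate}
We claim that in both cases, for every $k$ orthogonal to $\nu$,
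\begin{equation}\label{eq:monotone}
 \tau\mapsto\sigma\,\eta\cdot S(k+\tau\nu)\eta
 \quad\text{is even, and non-decreasing on }[0,\pi].
\end{equation}

Let $R$ be the reflection in the hyperplane $\nu\cdot x=o$. We consider
only the bonds whose direction $l\in\{1,2\}$ has $\eta_l\ne0$. For such a
bond put
\[
 Y(b)=\beta\eta_l\,\e^{\ii k\cdot m(b)}J(b),\qquad
 \ell(b)=\nu\cdot m(b)-o\in\Z+\tfrac12,
\]
and call $\ell(b)$ its level. Then $\ell(Rb)=-\ell(b)$ and
$Y(b)\circ R=\sigma Y(Rb)$. For $n\in\Z$, let
\[
 c(n)=\sum_{l:\,\eta_l\ne0}\ \sum_{b':\,\ell(b')=\ell(b_l)+n}
 \E_{\beta,h}\bigl[\,\overline{Y(b_l)}\,Y(b')\bigr].
\]
This sequence is summable. It is real and even, by translation and
reflection invariance. By the definition of $S$,
\begin{equation}\label{eq:series}
 \eta\cdot S(k+\tau\nu)\eta=\mathrm{const}-2\sum_{n\ge1}c(n)\cos(n\tau),
\end{equation}
where the constant does not depend on $\tau$.

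The bonds of a given level and direction form a single orbit under the
lattice translations orthogonal to $\nu$. Choose a bond $b_{p,l}$ of level
$p+1/2$ and direction $l$. Given real numbers $\xi_0,\dots,\xi_P$, apply
reflection positivity \eqref{eq:RP} to
\[
 X=\sum_{p=0}^P\xi_p\sum_{l:\,\eta_l\ne0}\ \sum_{y\in\Lda_n,\ y\perp\nu}Y(b_{p,l}+y).
\]
Dividing by the number of translations $y$ and letting $n\to\infty$, we
obtain
\[
 \sigma\sum_{p,q=0}^P\xi_p\xi_q\,c(p+q+1)\ge0.
\]
By Hamburger's theorem, there is a finite positive measure $\mu$ with
$\sigma c(n+1)=\int\lambda^n\mu(\dd\lambda)$ for $n\ge0$. It is supported
in $[-1,1]$, because $c$ is bounded. For $0<\tau<\pi$, Abel summation gives
\[
 \sigma\sum_{n\ge1}c(n)\cos(n\tau)
 =\int\frac{\cos\tau-\lambda}{1-2\lambda\cos\tau+\lambda^2}\,\mu(\dd\lambda).
\]
The derivative of the integrand with respect to $\cos\tau$ equals
$(1-\lambda^2)/(1-2\lambda\cos\tau+\lambda^2)^2\ge0$. Together with
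\eqref{eq:series} and continuity, this proves \eqref{eq:monotone}.

Now let $k$ be as in the statement. The diagonal entries of $S$ are even
in each coordinate, so we may assume $k_1,k_2\ge0$. Put
$k^*=(0,k_1+k_2,k_3,\dots,k_d)$. Case (a), applied for $j=2,\dots,d$ in
turn, gives $S_{11}(k^*)\ge S_{11}(0)$. The reflection $x_1\mapsto-x_1$
shows that $S_{12}$ is odd in the first coordinate, so $S_{12}(k^*)=0$.
The points $k$ and $k^*$ lie on the same line of case (b), with parameters
$\tau=(k_1-k_2)/2$ and $\tau^*=-(k_1+k_2)/2$. Since $|\tau|\le|\tau^*|$,
we conclude with $\eta=(1,-1)$ that
\[
 2\bigl(S_{11}(k)+S_{22}(k)\bigr)\ge\eta\cdot S(k)\eta\ge\eta\cdot S(k^*)\eta
 =S_{11}(k^*)+S_{22}(k^*)\ge S_{11}(0).
\]
The first and last inequalities use that $S$ is positive semidefinite.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
The Fej\'er kernel $\Phi_r(k)=\prod_{j=1}^drD_r(k_j)/(2\pi)$ is a
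probability density on $[-\pi,\pi]^d$. For $r\ge r_0$ it gives mass at
least $4/5$ to the set $\{|k_1|,|k_2|\le\pi/2\}$. By \eqref{eq:T}, the
symmetry between the first two directions, and Lemmas~\ref{lem:momentum}
and~\ref{lem:field},
\[
 T_h(r,r)=\int S_{11}\Phi_r\,\dd k=\frac12\int(S_{11}+S_{22})\Phi_r\,\dd k
 \ge\frac15S_{11}(0)\ge\frac15\limsup_{L\to\infty}\Ups_{L,1}(\beta).
\]
For fixed $r$, the left-hand side is a finite linear combination of
expectations $\E_{\beta,h}[\cos\ip q\theta]$ with $\sum_xq(x)=0$. By
Lemma~\ref{lem:regular}(ii), it converges to $T_0(r,r)$ as $h\downarrow0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:small}}
In this subsection $h=0$. We show that a thin box has small local
stiffness at any temperature, and that the difference between a thin box
and a cube is controlled by $g_\beta$.

\subsubsection{Thin boxes}
\begin{lemma}\label{lem:thin}
If $r=N^2s$, then $T_0(s,r)\le C/N$.
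\end{lemma}
\begin{proof}
In zero field, a shift of the angles gives $Z(A)=Z(A-\nabla f)$. Hence,
by \eqref{eq:S}, for finitely supported $A$ and $f$,
\begin{equation}\label{eq:gauge}
 \cS_\beta(A)=\cS_\beta(A-\nabla f)\le\beta\sum_b\kappa_b\bigl(A(b)-\nabla f(b)\bigr)^2.
\end{equation}
Put $\ell=Ns$ and $f(x)=f_1(x_1)f_2(x_2,\dots,x_d)$. Here $f_1(t)=t$ on
$[0,s]$, $f_1$ decreases linearly to zero on $[s,s+\ell]$, and $f_1=0$
elsewhere. The second factor is $f_2=(1-\rho/\ell)_+$, where $\rho$ is the
$\ell^\infty$ distance to $[0,r-1]^{d-1}$.

Take $A=A_{s,r}$ in \eqref{eq:gauge}. Among the bonds $(x,x+e_1)$ with
$0\le x_1<s$, only those with $0<\rho<\ell$ contribute, for a total of at
most $Cs\ell r^{d-2}$. Those with $s\le x_1<s+\ell$ contribute at most
$C(s/\ell)^2\ell r^{d-1}$. In the other directions $|\nabla f|\le s/\ell$,
and $\nabla f$ is non-zero on at most $C\ell^2r^{d-2}$ bonds. Dividing by
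$sr^{d-1}$, we get
\[
 T_0(s,r)\le C\Bigl(\frac\ell r+\frac s\ell+\frac sr\Bigr)\le\frac CN.\qedhere
\]
\end{proof}

\subsubsection{A reflection bound for the current}
\begin{lemma}\label{lem:current}
For every $\beta>0$ and every integer $t\ne0$,
\[
 \beta\sum_{x:\,x_1=t}\bigl|\E_\beta[J_1(0)J_1(x)]\bigr|\le g_\beta(2|t|).
\]
\end{lemma}
\begin{proof}
By symmetry we may take $t\ge1$. Let $R$ be the reflection in the
hyperplane $x_1=1/2$, and let $\E$ be the expectation in a large box $\Lda$
with $R\Lda=\Lda$. As in Appendix~\ref{app:fold}, write
\[
 \theta(x)=\varphi(x)+\psi(x),\qquad\theta(Rx)=\varphi(x)-\psi(x),\qquad x_1\ge1.
\]
The law of $(\varphi,\psi)$ is invariant under $\psi\mapsto-\psi$. It gives
non-negative expectation to the cone $\cP$ of polynomials with
non-negative coefficients in the sines and cosines of these variables.

For $x_1=1$, the current across the hyperplane is
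$I_x=J_1(x-e_1)=\sin2\psi(x)$. It belongs to $\cP$ and is odd in $\psi$.
Let $u=(t+1)e_1$ and $v=te_1$. Keeping only the terms which are even in
$\psi$, we find
\begin{align*}
 \E[I_x\sin(\theta(u)-\theta(v))]
 &=\E\bigl[I_x\cos(\varphi(u)-\varphi(v))\sin(\psi(u)-\psi(v))\bigr],\\
 \E[I_x\sin(\theta(u)-\theta(Rv))]
 &=\E\bigl[I_x\cos(\varphi(u)-\varphi(v))\sin(\psi(u)+\psi(v))\bigr].
\end{align*}
The function $\cos(\varphi(u)-\varphi(v))$ belongs to $\cP$, and so do both
functions $\sin(\psi(u)+\psi(v))\pm\sin(\psi(u)-\psi(v))$. Therefore
\[
 \bigl|\E[I_xJ_1(v)]\bigr|\le\E[I_x\sin(\theta(u)-\theta(Rv))].
\]
The sum of the right-hand side over $x$ can be computed exactly. Apply
\eqref{eq:ward} with $X=\sin(\theta(u)-\theta(Rv))$ and with $f$ the
indicator of $\Lda\cap\{x_1\ge1\}$. This gives
\[
 \beta\sum_{x\in\Lda:\,x_1=1}\E[I_x\sin(\theta(u)-\theta(Rv))]
 =\E[\cos(\theta(u)-\theta(Rv))].
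\]
Since $u-Rv=2te_1$, the lemma follows on letting $\Lda$ increase to
$\Z^d$, by Fatou's lemma and translation invariance.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
For $s\le r$, the difference $(1-|t|/r)_+-(1-|t|/s)_+$ lies in $[0,|t|/s]$
and vanishes for $|t|\ge r$. By \eqref{eq:T} and Lemma~\ref{lem:current},
\[
 T_0(r,r)-T_0(s,r)\le\frac{2\beta}s\sum_{t=1}^rt\,g_\beta(2t).
\]
Now take $r=N^2s$ and use Lemma~\ref{lem:thin}.
\end{proof}

\section{Proof of the lower bound: Theorem~\ref{thm:lower}}\label{sec:lower}
Fix $j$, $\alpha$ and an inverse temperature $\gamma>0$. For
$q:\T_L\to\Z$, let $\Gamma(q)$ and $\Gamma'(q)$ be the expectations of
$\e^{\ii\ip q\theta}$ on $\T_L$ with twists $0$ and $A=\alpha\one_j/L$,
respectively. For a bond $b=(x,y)$, set
\[
 \Delta(b)=\Gamma(\delta_y-\delta_x)
 -\operatorname{Re}\bigl[\e^{\ii A(b)}\Gamma'(\delta_y-\delta_x)\bigr].
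\]
By Lemma~\ref{lem:ginibre}(i), $\Delta(b)\ge0$. By translation invariance,
it takes the same value $\Delta_j$ on all bonds in direction $j$. Thus
\begin{equation}\label{eq:dF}
 \partial_\gamma F_{L,j}(\gamma,\alpha)=\sum_b\kappa_b\Delta(b)\ge\kappa_jL^d\Delta_j.
\end{equation}

To bound $\Delta_j$, we move one point of the two-point function around
the torus. For $0\le t\le L$, put
\[
 q_t=\delta_{te_j}-\delta_0,\qquad
 w_t=\e^{\ii\alpha t/L}\,\frac{\Gamma'(q_t)}{\Gamma(q_t)},\qquad
 m_L(\gamma)=\min_t\Gamma(q_t).
\]
Lemma~\ref{lem:ginibre}(ii), with $q=q_t$, $a=q_{t+1}-q_t$ and
$\omega=\e^{-\ii\alpha/L}$, gives
$|w_{t+1}-w_t|\le\sqrt{2\Delta_j}/m_L(\gamma)^2$. Since $q_0=q_L=0$, we
have $w_0=1$ and $w_L=\e^{\ii\alpha}$. Consequently,
\[
 2(1-\cos\alpha)=|w_L-w_0|^2\le\frac{2L^2\Delta_j}{m_L(\gamma)^4}.
\]
We insert this in \eqref{eq:dF} and integrate, obtaining
\begin{equation}\label{eq:finite-lower}
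 L^{2-d}F_{L,j}(\beta,\alpha)\ge(1-\cos\alpha)\,\kappa_j\int_0^\beta m_L(\gamma)^4\,\dd\gamma,
 \qquad
 \Ups_{L,j}(\beta)\ge\kappa_j\int_0^\beta m_L(\gamma)^4\,\dd\gamma.
\end{equation}
The second bound follows from the first as $\alpha\to0$.

It remains to estimate $m_L$. Write $G_L(x)=\Gamma(\delta_x-\delta_0)$.
Reflection positivity in the hyperplane $x_j=t/2$ and the Cauchy--Schwarz
inequality give $G_L(te_j+y)\le G_L(te_j)$ for $1\le t\le L/2$ and
$y\perp e_j$. We average over $y$ and use the infrared bound
\eqref{eq:FSS}:
\[
 G_L(te_j)\ge L^{-d}\sum_{k\parallel e_j}\widehat G_L(k)\,\e^{\ii k_jt}
 \ge L^{-d}\widehat G_L(0)-CL^{2-d}.
\]
By Lemma~\ref{lem:IR}, $\liminf_Lm_L(\gamma)\ge M(\gamma)^2$ for every
regular $\gamma$, and hence for almost every $\gamma$. The theorem follows
from \eqref{eq:finite-lower} and Fatou's lemma.\qed

\appendix
\section{Correlation inequalities}\label{app:ineq}
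The method of this appendix is the duplication of variables of
\citet{Ginibre}. The inequalities are known, or are simple variants of
known ones.

\subsection{Two copies of the model}
Let $\Lda$ be a finite set and $\mathcal C$ a finite subset of $\Z^\Lda$,
and write $\ip q\theta=\sum_xq(x)\theta(x)$. Given couplings $K_c\ge0$ and
phases $A_c\in\R$, consider the weight
\[
 \exp\Bigl[\sum_{c\in\mathcal C}K_c\cos\bigl(\ip c\theta+A_c\bigr)\Bigr].
\]
Bonds correspond to $c=\delta_y-\delta_x$, and fields to $c=\delta_x$. Let
$\Gamma(q)$ be the expectation of $\e^{\ii\ip q\theta}$ for couplings $K$
and zero phases. It is real and even in $q$. Let $\Gamma'(q)$ be the same
expectation for couplings $0\le K'\le K$ and arbitrary phases $A$.

\begin{lemma}\label{lem:gram}
There are vectors $(V_q)_{q\in\Z^\Lda}$ in a complex Hilbert space such that
\[
 (V_{s+t},V_{s-t})=\Gamma(s)\Gamma'(t),\qquad s,t\in\Z^\Lda.
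\]
The inner product is linear in its first argument.
\end{lemma}
\begin{proof}
Let $\theta$ and $\theta'$ be the angles of the two models, and let $Z$ and
$Z'$ be their partition functions. Substitute $\theta=\varphi-\psi$ and
$\theta'=\varphi+\psi$. This is a surjective homomorphism of compact
groups, so it preserves the uniform measure. With
$\varphi_c=\ip c\varphi+A_c/2$ and $\psi_c=\ip c\psi+A_c/2$, the product
of the two weights is
\[
 \exp\Bigl[\sum_c(K_c+K'_c)\cos\varphi_c\cos\psi_c
 +\sum_c(K_c-K'_c)\sin\varphi_c\sin\psi_c\Bigr].
\]
Expanding the exponential writes this as $\sum_mf_m(\varphi)f_m(\psi)$,
with real functions $f_m$ such that $\sum_m\|f_m\|_\infty^2<\infty$. Let
$V_q\in\ell^2$ have coordinates
$(ZZ')^{-1/2}\int f_m(\varphi)\e^{\ii\ip q\varphi}\dd\varphi$. The claim
follows from
$\ip{s+t}\varphi-\ip{s-t}\psi=\ip s\theta+\ip t{\theta'}$.
\end{proof}

Part (i) of the next lemma is due to \citet{Ginibre} and \citet{MMP}.
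Inequalities of the type (ii) underlie the uniqueness results of
\citet{MMP} and \citet{FP}.

\begin{lemma}\label{lem:ginibre}
For all $a,q\in\Z^\Lda$ and all $\omega\in\mathbb C$ with $|\omega|=1$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\Gamma'(a)|\le\Gamma(a)$;
\item $|\Gamma(q)\Gamma'(q+a)-\omega\,\Gamma(q+a)\Gamma'(q)|^2
\le2\Gamma(a)-2\operatorname{Re}[\overline\omega\,\Gamma'(a)]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\|V_{\pm a}\|^2=\Gamma(a)$ and $(V_a,V_{-a})=\Gamma'(a)$, which
gives (i). The right-hand side of (ii) is $\|V_a-\omega V_{-a}\|^2$, and
the left-hand side is $|(V_a-\omega V_{-a},V_{-2q-a})|^2$. It remains to
note that $\|V_{-2q-a}\|\le1$.
\end{proof}

Let $Z(A)$ be the partition function with couplings $K$ and phases $A$. Put
$F(A)=\log[Z(0)/Z(A)]$ and $\cS(A)=\partial_s^2F(sA)|_{s=0}$. The upper
bound below is the analogue of an inequality of \citet{RSD} for lattice
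Gaussians.

\begin{lemma}\label{lem:twist}
Both $F(A)$ and $\cS(A)$ are non-decreasing in each coupling, and
\[
 0\le F(A)\le\frac12\cS(A)\le\frac12\sum_cK_cA_c^2.
\]
\end{lemma}
\begin{proof}
With $K'=K$, Lemma~\ref{lem:ginibre}(i) gives
$\partial F/\partial K_c=\Gamma(c)-\operatorname{Re}[\e^{\ii A_c}\Gamma'(c)]\ge0$.
Also $F=0$ when $K=0$, so $F\ge0$. Since $F$ is even,
$\cS(A)=\lim_{s\to0}2F(sA)/s^2$, and $\cS$ is non-decreasing too. The
substitution in the proof of Lemma~\ref{lem:gram} gives
\[
 Z(A-B)Z(A+B)=\iint\exp\Bigl[\sum_c2K_c\cos(\ip c\varphi+A_c)
 \cos(\ip c\psi+B_c)\Bigr]\dd\varphi\,\dd\psi.
\]
After expansion, this has the form $\sum_mu_m(A)u_m(B)$ with real $u_m$.
The Cauchy--Schwarz inequality with $B=0$ yields $Z(A)^4\le Z(2A)Z(0)^3$,
that is, $F(2A)\le4F(A)$. Hence $F(A)\le4^nF(2^{-n}A)\to\cS(A)/2$. Finally,
$\cS(A)=\sum_cK_cA_c^2\Gamma(c)-\E[(\sum_cK_cA_c\sin\ip c\theta)^2]$,
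which gives the last inequality.
\end{proof}

Let $\cP$ be the cone of polynomials with non-negative coefficients in the
variables $\cos\varphi(x)$, $\sin\varphi(x)$, $\cos\psi(x)$ and
$\sin\psi(x)$. It contains $\cos(\varphi(x)-\varphi(y))$ and
$\cos(\psi(x)-\psi(y))$. Every monomial has non-negative integral, so
\begin{equation}\label{eq:cone}
 \iint X\e^{Y}\,\dd\varphi\,\dd\psi\ge0,\qquad X,Y\in\cP.
\end{equation}
The following Gaussian inequality goes back to \citet{Dunlop} and
\citet{KPV}.

\begin{lemma}\label{lem:gauss}
In the setting of Proposition~\ref{prop:diff}, for any sites $x,y,u,v$,
\[
 \Gamma(\delta_x+\delta_y-\delta_u-\delta_v)\le G(x,u)G(v,y)+G(x,v)G(u,y).
\]
\end{lemma}
\begin{proof}
Take two copies $\theta=\varphi-\psi$ and $\theta'=\varphi+\psi$ of the
model. Their joint weight is $\e^Y$ with $Y\in\cP$. Write
$c_x=\cos\theta(x)$ and $s_x=\sin\theta(x)$, and use primes for the second
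copy. The functions $c_x\pm c'_x$ and $s'_x\pm s_x$ belong to $\cP$. Hence
so does $(c_xc_u-c'_xc'_u)(s'_vs'_y-s_vs_y)$. By \eqref{eq:cone} and
rotation invariance,
\[
 \E[c_xc_us_vs_y]\le\E[c_xc_u]\,\E[s_vs_y]=\tfrac14G(x,u)G(v,y).
\]
Expanding in exponentials, eight times the left-hand side equals
\[
 \Gamma(\delta_x+\delta_y-\delta_u-\delta_v)
 +\Gamma(\delta_x+\delta_v-\delta_u-\delta_y)
 -\Gamma(\delta_x+\delta_u-\delta_v-\delta_y).
\]
Add the same inequality with $u$ and $v$ exchanged. The last two terms
cancel, and the lemma follows.
\end{proof}

\subsection{Folding}\label{app:fold}
Let $R$ be the reflection in a hyperplane $x_j=n+1/2$ or $x_1-x_2=n$, where
$n\in\Z$. Consider the XY model without field or twist in a box which is
invariant under $R$. For $x$ on one fixed side of the hyperplane, write
$\theta(x)=\varphi(x)+\psi(x)$ and $\theta(Rx)=\varphi(x)-\psi(x)$. For $x$
on the hyperplane, write $\theta(x)=\varphi(x)$ and $\psi(x)=0$.

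In the exponent of the weight, a bond and its mirror image together
contribute $2\beta\kappa_b\cos\nabla\varphi(b)\cos\nabla\psi(b)$. A bond
inside the hyperplane contributes $\beta\kappa_b\cos\nabla\varphi(b)$. A
bond joining $x$ to $Rx$ contributes $\beta\kappa_b(2\cos^2\psi(x)-1)$. The
density of $(\varphi,\psi)$ is therefore proportional to $\e^Y$ with
$Y\in\cP$, and it is invariant under $\psi\mapsto-\psi$. By
\eqref{eq:cone}, every element of $\cP$ has non-negative expectation. This
gives the inequalities of \citet{MMS} for the XY model.

\begin{lemma}\label{lem:MMS}
The function $G_\beta(x)$ is non-increasing in each $|x_j|$. If
$x_1\ge x_2$, then $G_\beta(x+e_1-e_2)\le G_\beta(x)$.
\end{lemma}
\begin{proof}
For $u$ and $v$ on the chosen side,
\[
 \E[\cos(\theta(u)-\theta(v))-\cos(\theta(u)-\theta(Rv))]
 =2\,\E[\cos(\varphi(u)-\varphi(v))\sin\psi(u)\sin\psi(v)]\ge0.
\]
Take $u=0$ and $v=x$, and let the box increase to $\Z^d$. For the first
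claim, assume $x_j\ge0$ and choose $R$ with $Rx=x+e_j$. For the second,
choose $R$ with $Rx=x+e_1-e_2$.
\end{proof}

\section{Infinite-volume limits and the infrared bound}\label{app:states}
\subsection{Free and wired limits}
Call a finitely supported $q:\Z^d\to\Z$ a \emph{charge}, and call it
\emph{neutral} if $\sum_xq(x)=0$. Let
$\Gamma^{\mathrm f}_n(q)=\E_{\Lda_n,\beta,h}[\cos\ip q\theta]$. Let
$\Gamma^{\mathrm w}_n(q)$ be the same expectation when all angles outside
$\Lda_n$ are fixed to zero, which amounts to extra fields on the boundary
of $\Lda_n$. Starting from a larger box or a large torus, one obtains the
first model by deleting bonds. One obtains the second by sending the
fields outside $\Lda_n$ to infinity. By Lemma~\ref{lem:ginibre}(i),
$\Gamma^{\mathrm f}_n(q)$ therefore increases to a limit
$\Gamma^{\mathrm f}(q)$, and $\Gamma^{\mathrm w}_n(q)$ decreases to a limit
$\Gamma^{\mathrm w}(q)$. Moreover, for $q$ supported in $\Lda_n$ and large $L$,
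\begin{equation}\label{eq:sandwich}
 \Gamma^{\mathrm f}_n(q)\le\E_{\T_L,\beta,h}[\cos\ip q\theta]\le\Gamma^{\mathrm w}_n(q).
\end{equation}
The limits are the same along any sequence of boxes increasing to $\Z^d$.
They are thus invariant under translations and under the lattice
symmetries which preserve the couplings, and they are non-decreasing in
$\beta$ and $h$. The free limit defines $\E_{\beta,h}$. Since all Fourier
coefficients of $\e^{K\cos\theta}$ are positive for $K>0$, we have
$\Gamma^{\mathrm f}(q)>0$ if $q$ is neutral or $h>0$.

\begin{definition}\label{def:regular}
We call $\beta$ \emph{regular} if $\Gamma^{\mathrm f}=\Gamma^{\mathrm w}$ on
neutral charges at $h=0$. For $h>0$, we call $(\beta,h)$ \emph{regular} if
$\Gamma^{\mathrm f}=\Gamma^{\mathrm w}$ on all charges.
\end{definition}
In both cases the torus measures converge to the free limit, by
\eqref{eq:sandwich} and, when $h=0$, rotation invariance. The next lemma is
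essentially contained in \citet{MMP}.

\begin{lemma}\label{lem:regular}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item All but countably many $\beta$ are regular. For each $\beta$, the
pair $(\beta,h)$ is regular for all but countably many $h>0$.
\item If $\beta$ is regular and $q$ is neutral, then
$\E_{\beta,h}[\cos\ip q\theta]\to\E_\beta[\cos\ip q\theta]$ as
$h\downarrow0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The pressures $|\Lda_n|^{-1}\log Z$ of the free and wired models are convex
in $\beta$ and in $h$, and they have the same limit. Where this limit is
differentiable in one of the variables, the corresponding derivatives
converge. Along any line on which the other variable is fixed, this fails
at countably many points at most. Recall that
$\Gamma^{\mathrm f}\le\Gamma^{\mathrm w}$. Differentiability in $\beta$ at
$h=0$ thus gives $\Gamma^{\mathrm f}(a)=\Gamma^{\mathrm w}(a)$ for all
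$a=\pm(\delta_{x+e_j}-\delta_x)$. Differentiability in $h$ gives the same
for all $a=\pm\delta_x$. For such $a$, Lemma~\ref{lem:ginibre}(ii) with
$\omega=1$ yields in the limit
\[
 \Gamma^{\mathrm w}(q)\Gamma^{\mathrm f}(q+a)=\Gamma^{\mathrm w}(q+a)\Gamma^{\mathrm f}(q).
\]
So the ratio $\Gamma^{\mathrm w}/\Gamma^{\mathrm f}$ is unchanged by adding
$a$. It therefore equals one on the group generated by these charges, which
proves (i). For (ii), note that $\E_{\beta,h}[\cos\ip q\theta]$ lies between
$\E_\beta[\cos\ip q\theta]$ and $\Gamma^{\mathrm w}_n(q)$. Let
$h\downarrow0$ and then $n\to\infty$.
\end{proof}

\subsection{Reflection positivity}
We quote two standard results \citep{FSS,FILS}. Let $R$ be one of the
reflections of Appendix~\ref{app:fold}. If $X$ is a continuous local
function of the angles in one of the two closed half-spaces, then
\begin{equation}\label{eq:RP}
 \E_{\beta,h}\bigl[\,\overline{X\circ R}\;X\bigr]\ge0.
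\end{equation}
Indeed, this holds in every box invariant under $R$, and it passes to the
limit. On $\T_L$ the same inequality holds for coordinate hyperplanes
through sites or through midpoints of bonds. The second result is the
infrared bound. With $G_L(x)=\E_{\T_L,\beta}[\cos(\theta(x)-\theta(0))]$,
it states that
\begin{equation}\label{eq:FSS}
 0\le\widehat G_L(k):=\sum_{x\in\T_L}G_L(x)\e^{-\ii k\cdot x}\le\frac{C}{|k|^2},
 \qquad k\in\frac{2\pi}L\Z^d\cap(-\pi,\pi]^d,\quad k\ne0.
\end{equation}

The function $G_\beta$ is positive definite, so it is the Fourier transform
of a probability measure $\nu_\beta$. By dominated convergence, the limit
defining $M(\beta)^2$ exists and equals $\nu_\beta(\{0\})$.

\begin{lemma}\label{lem:IR}
If $\beta$ is regular, then
$\nu_\beta(\dd k)\le M(\beta)^2\delta_0(\dd k)+C|k|^{-2}\dd k$, and
$L^{-d}\widehat G_L(0)\to M(\beta)^2$.
\end{lemma}
\begin{proof}
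As $G_L\to G_\beta$ pointwise, the probability measures
$L^{-d}\sum_k\widehat G_L(k)\delta_k$ converge weakly to $\nu_\beta$. Away
from the origin, \eqref{eq:FSS} passes to the limit and gives the first
claim. It also shows that the momenta with $0<|k|\le\varepsilon$ carry mass
at most $C\varepsilon^{d-2}$, uniformly in $L$. Hence the atoms at the
origin converge.
\end{proof}

\end{document}
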